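# The Riemann–Hilbert correspondence for all q-Painlevé equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for $|q|\ne1$ and all values of the other parameters, the space of initial conditions of every $q$-Painlevé equation is biholomorphic to the complement of the elliptic curve $\mathbb C^*/q^{\mathbb Z}$ in a weak del Pezzo surface. Surface type $A^{(1)}_{d-1}$ gives degree $d$, and every such complement occurs. The map is canonical and symplectic, and it is given by Birkhoff's connection data for any faithful Fuchsian Lax pair. This settles, in corrected form, the multiplicative case of a conjecture of Chekhov, Mazzocco and Rubtsov, and confirms the answer conjectured by Roffelsen and Stokes.

## 1. Introduction

### The problem and previous results

For a differential Painlevé equation, the Riemann–Hilbert map sends the space of initial conditions to an affine cubic surface, and is generically biholomorphic [PS]. Chekhov, Mazzocco and Rubtsov [CMR, Conjecture 7.1] conjectured that the discrete equations in Sakai's classification [Sa] likewise have affine del Pezzo surfaces as monodromy manifolds. Ramis and Sauloy [RSa] extended the conjecture. Roffelsen and Stokes [RSt] recently conjectured that type $A_k^{(1)}$, for $0\le k\le 8$, corresponds to del Pezzo surfaces of degree $k+1$ with an elliptic curve at infinity.

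The known results on $q$-Painlevé equations treat individual equations, under conditions on the parameters.

- For $q$-$P_{VI}$, Ohyama, Ramis and Sauloy [ORS] studied the monodromy space, and Joshi and Roffelsen [JR2] identified it with an affine Segre surface; see also [Ro]. Its curve at infinity is generically elliptic [JMR].
- Joshi and Roffelsen [JR1] treated a $q$-$P_{IV}$ equation.
- For the first type above $q$-$P_{VI}$, namely $A_2^{(1)}$, Mazzocco, Nefedova and Rubtsov [MNR] pose the description of the monodromy manifold of Park's $3\times3$ system [Pa] as an open problem.

Outside the multiplicative case, Rains [Ra] constructed an elliptic Riemann–Hilbert correspondence, and [MNR] treats the additive type $A_2^{(1)*}$.

We treat all ten multiplicative types at once.

### Definitions

A *Sakai pair of type $d$* is a smooth projective rational surface $Y$ with an anticanonical cycle of rational curves $D=D_1+\dots+D_d$ such that $D\cdot D_i=0$ for all $i$. For $d=1$, the curve $D$ is nodal. These are Sakai's types $A_0^{(1)*}$ for $d=1$ and $A^{(1)}_{d-1}$ for $2\le d\le9$, with two types for $d=8$. The space of initial conditions is $U=Y\setminus D$. It carries a symplectic form $\omega$ with simple poles on $D$.

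Let $\Lambda_Y\subset\operatorname{Pic}Y$ be the orthogonal complement of the $D_i$. The parameters of the equation are the values of
$$\chi:\Lambda_Y\to\operatorname{Pic}^0D\cong\mathbb C^*,\qquad \chi(\alpha)=\alpha|_D,$$
and $q=\chi(D)$. Reversing the orientation of the cycle inverts $\chi$. **We assume $|q|\neq1$ and orient $D$ so that $|q|<1$.** Put $\ell=-\log|q|$ and $E_q=\mathbb C^*/q^{\mathbb Z}$.

A *del Pezzo pair of degree $d$* is a smooth projective surface $S$ with a smooth connected curve $E\in|-K_S|$ such that $E^2=d>0$. Then $S$ is a weak del Pezzo surface. Its open part $S\setminus E$ is the minimal resolution of the affine del Pezzo surface $\mathcal M=\operatorname{Spec}\mathbb C[S\setminus E]$, and equals $\mathcal M$ if there are no $(-2)$-curves. Put $\Lambda_S=E^\perp\subset\operatorname{Pic}S$.

For a divisor $Z$, we write $\|s_Z\|$ for the norm of the canonical section of $\mathcal O(Z)$ in any smooth metric.

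### Results

**Theorem A.** *Let $(Y,D)$ be a Sakai pair of type $d$ with $|q|<1$. There are a del Pezzo pair $(S,E)$ of degree $d$, with $E\cong E_q$, and a biholomorphism*
$$\mathrm{RH}:Y\setminus D\longrightarrow S\setminus E$$
*with the following properties.*

1. *It takes $\omega$ to a 2-form with a simple pole on $E$.*
2. *Near infinity,*
$$-\log\|s_E\|=\frac d{2\ell}\log^2\|s_D\|+O\big(\big|\log\|s_D\|\big|\big).\tag{1}$$
*Hence a holomorphic function $F$ on $U$ belongs to $\mathbb C[\mathcal M]$ if and only if $\log^+|F|=O(1+\log^2\|s_D\|)$. This determines $(S,E,\mathrm{RH})$ up to unique isomorphism.*
3. *It induces an isometry $\Lambda_Y/\mathbb ZD\cong\Lambda_S$ and an isomorphism $\operatorname{Pic}^0E\cong\mathbb C^*/q^{\mathbb Z}$, under which $\alpha|_E=\chi(\alpha)\bmod q^{\mathbb Z}$.*
4. *Every isomorphism of Sakai pairs, in particular every step of a $q$-Painlevé equation, becomes an isomorphism of del Pezzo pairs.*

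**Theorem B.** *Every del Pezzo pair $(S,E)$ arises in this way, for every $q$ with $0<|q|<1$ and $E\cong E_q$.*

The construction uses no Lax pair. The next theorem compares it with linear monodromy. The terms are defined in Section 7.

**Theorem C.** *For any $q$-Painlevé equation with $|q|<1$, the moderate first integrals are exactly the elements of $\mathbb C[\mathcal M]$. The monodromy invariants of every Fuchsian Lax pair lie in $\mathbb C[\mathcal M]$. If the Lax pair is faithful, then $\mathbb C[\mathcal M]$ consists exactly of those rational functions of its monodromy invariants that are holomorphic on $U$.*

In Section 8 we apply this to $3\times 3$ systems of the shape of Park's, and obtain the monodromy manifold as an explicit cubic surface (Theorem D).

| $d$ | Sakai type | Monodromy manifold |
|---|---|---|
| 1 | $A_0^{(1)*}$, $q$-$P(E_8)$ | sextic in $\mathbb C^3$ with weights $(1,2,3)$ |
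| 2 | $A_1^{(1)}$, $q$-$P(E_7)$ | quartic in $\mathbb C^3$ with weights $(1,1,2)$ |
| 3 | $A_2^{(1)}$, $q$-$P(E_6)$ | cubic in $\mathbb C^3$ |
| 4 to 8 | $A_{d-1}^{(1)}$ | del Pezzo surface of degree $d$ in $\mathbb C^d$ |
| 9 | $A_8^{(1)}$ | complement of a smooth cubic in $\mathbb P^2$ |

The first three rows are the surfaces $\widetilde E_8,\widetilde E_7,\widetilde E_6$ quantised by Etingof and Ginzburg [EG]. The table in [CMR] instead matches these three Sakai types with cubic surfaces having a nodal cubic, a conic plus a line, and a triangle at infinity. That matching needs correction: those surfaces generically have Euler characteristics $8,7,6$, while $U$ has Euler characteristic $12-d=11,10,9$.

Theorems A and B also have two consequences in complex geometry.

**Corollary E.**

1. *Write $q=e^{2\pi i\tau}$. For every $\tau'\in SL_2(\mathbb Z)\tau$, the space $U$ is biholomorphic to a space of initial conditions with the same $d$ and with $q'=e^{2\pi i\tau'}$.*
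2. *For every del Pezzo pair, $S\setminus E$ contains $(\mathbb C^*)^2$ as the complement of a closed analytic curve, and the symplectic form is log-canonical there. This applies in particular to the complement of a smooth plane cubic.*

**Scope.** The hypothesis $|q|\ne1$ is necessary (Section 5). We do not treat elliptic or additive equations. Theorems A and B cover all multiplicative types, but we verify the growth condition of Theorem C only for Fuchsian Lax pairs.

**Method.** We remove $D$ and insert an elliptic curve in its place. The local model is the parabolic Inoue surface, in its toric description [Od]. Changing a boundary curve by means of a model appears, for other boundaries, in [LTV] and [AD]. Ueda [Ue] showed that a nodal curve with $|q|\neq 1$ has pseudoconcave neighbourhoods, and Lemma 1 below is in the spirit of his work. Ends with similarly slow asymptotics are compactified by $L^2$ methods, in the Calabi–Yau setting, in [HSVZ]. Here we solve a nonlinear Riemann–Hilbert problem on infinitely many circles.

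## 2. One end with two boundaries

Write points of $\mathbb T=(\mathbb C^*)^2$ as $z=(x,t)$. For $f\in\mathbb C^2$ put $ze^f=(xe^{f_1},te^{f_2})$. *Logarithmic derivatives* are derivatives with respect to $\log x$, $\log t$ and their conjugates. Define
$$\gamma(x,t)=(xt^{-d},qt),\qquad M=\begin{pmatrix}1&-d\\0&1\end{pmatrix},\qquad\omega_0=\frac{dx}x\wedge\frac{dt}t .$$
Then $\gamma(ze^f)=\gamma(z)e^{Mf}$, $\|M^{\pm n}\|=O(n)$, and $\gamma^*\omega_0=\omega_0$. We write
$$z_n=\gamma^nz=(x_n,t_n),\qquad x_n=x\,t^{-dn}q^{-dn(n-1)/2},\qquad t_n=q^nt.\tag{2}$$

**The elliptic boundary.** The quotient $L=(\mathbb C\times\mathbb C^*)/\gamma$ is a line bundle of degree $d$ on $E_q$. We identify $E_q$ with its zero section. With $a=-\log|t|$, the function
$$\rho=-\log|x|+\frac d{2\ell}\,a(a-\ell)$$
is $\gamma$-invariant, and $e^{-\rho}$ is a Hermitian norm on $L$.

Let $\Delta=\{z\in\mathbb T:|t|^d<|x|\le1\}$. We have $z_n\in\Delta$ exactly when $|x_n|\le1<|x_{n+1}|$. Since $\log|x_n|$ is a strictly convex quadratic function of $n$, this holds for at most one $n$. If $\rho>0$, it holds for exactly one $n$, because $|x|<1$ at the point of the orbit with $0\le a<\ell$. On $\Delta$,
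$$\Big|\rho-\frac d{2\ell}a^2\Big|\le\frac d2\,a.\tag{3}$$

**The cyclic boundary.** Put $u_j=xt^{-j}$ and $v_j=t/u_j$. Let $X\supset\mathbb T$ be the toric surface covered by the planes with coordinates $(u_j,v_j)$, $0\le j<d$. It is the minimal resolution of the surface $u_0v_{d-1}=t^d$.

The curve $\Gamma=\{t=0\}$ is a chain $\Gamma_0,\dots,\Gamma_d$, and $u_j$ is a coordinate on $\Gamma_j$. The end components are affine lines, and the others are $(-2)$-curves. The form $\omega_0$ has simple poles on $\Gamma$.

In the coordinates $(u_d,t)$ on the source and $(u_0,t)$ on the target, $\gamma$ is $(u,t)\mapsto(u,qt)$. So it extends across $t=0$ for $u\in\mathbb C^*$. For small $\epsilon$ let
$$W=\{|u_0|<3,\ |u_d|>1/3,\ |t|<\epsilon\}\subset X.$$
No power $\gamma^n$ with $|n|\ge2$ relates two points of $W$. Identifying $z$ with $\gamma z$ gives a complex surface $V_0$, in which $\Gamma$ closes up to a cycle $D_0$ of $d$ rational curves. The local equation $t$ of $D_0$ is well defined up to powers of $q$.

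The set $V_0\setminus D_0$ is open in $L\setminus E_q$. By (3), **punctured neighbourhoods of $D_0$ in $V_0$ are the same as punctured neighbourhoods of $E_q$ in $L$.**

## 3. A normal form near the cycle

**Lemma 1.** *For small $\epsilon$ there is a local biholomorphism $\pi:W\to Y$ with $\pi^{-1}(D)=\Gamma\cap W$, inducing an isomorphism $D_0\to D$, such that*
$$\pi(\gamma^{-1}z)=\pi\big(ze^{\beta(z)}\big)\tag{4}$$
*near the annulus $\{2/5\le|x|\le5/2,\ t=0\}$. Here $\beta$ is holomorphic, $\mathbb C^2$-valued, and zero on $t=0$.*

*Proof.* Take the infinite cyclic cover of a neighbourhood that retracts onto $D$. The preimage $\tilde D$ of $D$ is an infinite chain of $(-2)$-curves. The bundle $\mathcal O(-\tilde D)|_{\tilde D}$ has degree zero on each component, so it has a nowhere vanishing section $\nu$, unique up to a scalar. By the definition of $q$, one generator $g$ of the deck group satisfies $g^*\nu=q\nu$. Number the components so that $g\tilde D_j=\tilde D_{j-d}$.

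The divisor $\tilde D'=\sum j\tilde D_j$ also has degree zero on each component. Let $\mu$ trivialise $\mathcal O(-\tilde D')|_{\tilde D}$. Since $g^*\tilde D'=\tilde D'-d\tilde D$, we can rescale $\nu$ so that $g^*\mu=\mu\nu^{-d}$.

Let $\Gamma'$ be $\tilde D_0\cup\dots\cup\tilde D_d$ with its two outer nodes removed. If $d>1$, contract $\tilde D_1,\dots,\tilde D_{d-1}$ to a rational double point. The image of $\Gamma'$ is a Stein curve, so it has a Stein neighbourhood by Siu's theorem [Si]. Let $\Omega$ be the preimage of this neighbourhood, chosen so that $\Omega\cap\tilde D=\Gamma'$.

A line bundle on $\Omega$ of degree zero on the contracted curves is trivial near them, because the singularity is rational. Its first higher direct image therefore vanishes, and so does its $H^1$ on $\Omega$. Apply this to $\mathcal O(-2\tilde D)$ and $\mathcal O(-\tilde D-\tilde D')$. It follows that $\nu$ and $\mu$ lift to holomorphic functions $t$ and $x$ on $\Omega$. Near $\Gamma'$ their divisors are $\tilde D$ and $\tilde D'$.

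Consequently $xt^{-j}$ is a coordinate on $\tilde D_j$, and $(xt^{-j},t^{j+1}/x)$ are coordinates at $\tilde D_j\cap\tilde D_{j+1}$. Thus $(x,t)$ defines a map to $X$ that is a local biholomorphism along $\Gamma'$ and sends $\Gamma'$ isomorphically to $\Gamma$. It is invertible near any compact part of $\Gamma$. Let $\pi$ be this inverse followed by the covering map.

The identities for $g^*\nu$ and $g^*\mu$ give $t\circ g=qt(1+O(t))$ and $x\circ g=xt^{-d}(1+O(t))$ near the annulus in $\Gamma_d$. Since $\pi\circ g=\pi$, this proves (4). ∎

The function $\beta$ and its first logarithmic derivatives are $O(|t|)$.

Choose a smooth function $\xi(|x|)$ that is $0$ for $|x|\le1/2$ and $1$ for $|x|\ge3/4$. On the set where $|u_0|<4/3$, $|u_d|>3/4$ and $t$ is small, put
$$\varphi(z)=ze^{\xi\beta(z)}.$$
By (4), $\pi\circ\varphi$ takes the same value at $z$ and $\gamma z$. It therefore descends to a smooth map $h$ from a neighbourhood of $D_0$ to $Y$. This map is a local diffeomorphism along $D_0$ and a bijection $D_0\to D$. So $h$ is a diffeomorphism of neighbourhoods, and
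$$\|s_D\|\circ h\asymp|t|.\tag{5}$$

Using $h$, glue a small disc bundle of $L$ to $U$. By Section 2 the result is a compact Hausdorff topological manifold
$$S=U\sqcup E,\qquad E=E_q.$$
We must extend the complex structure across $E$. By (3), an error of size $|t|$ near $D_0$ has size about $\exp(-c\sqrt{-\log|x|})$ near $E$. This is weaker than any Hölder bound, so we construct the charts directly.

## 4. Inserting the elliptic curve

**Proposition 2.** *Every point of $\mathbb C^*$ has a neighbourhood $B$ with the following property. For some $r>0$ there is a smooth map $\eta:\{0<|x|<r\}\times B\to\mathbb C^2$ such that*
$$\Psi(z)=h\big([ze^{\eta(z)}]\big)\in U$$
*is holomorphic, where $[\,\cdot\,]$ denotes the class in $L$. As $x\to0$, the map $\eta$ and its first logarithmic derivatives tend to zero uniformly, and $|\Psi^*\omega/\omega_0|$ stays bounded above and below.*

*Proof.* Let $B$ be a small disc in the coordinate $\log t$, and fix $\lambda$ with $|q|<\lambda<1$. Let $N$ be a large integer. Constants $C$ do not depend on $n$ or $N$. Inside $\mathbb C^*\times B$ define
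$$Q_n=\{\tfrac12<|x_n|<2\},\qquad R_n=\{|x_n|<2,\ |x_{n+1}|>\tfrac12\}.$$
We have $x_n=t_n^dx_{n+1}$ and $|t_n|\le C|q|^n$. Hence the $R_n$ with $n\ge N$ cover $\{0<|x_N|<2\}$, only consecutive ones meet, and $R_{n-1}\cap R_n=Q_n$.

We seek holomorphic maps $f_n:R_n\to\mathbb C^2$ such that the formulas
$$\Psi(z)=\pi\big(z_ne^{M^nf_n(z)}\big),\qquad z\in R_n,\tag{6}$$
agree on overlaps. On $Q_n$ put $w=z_ne^{M^nf_{n-1}}$. The formula for $R_{n-1}$ gives $\pi(\gamma^{-1}w)=\pi(we^{\beta(w)})$. So it suffices to solve
$$f_n-f_{n-1}=M^{-n}\beta\big(z_ne^{M^nf_{n-1}}\big)\quad\text{on }Q_n.\tag{7}$$

*Step 1: the linear problem.* Consider the Banach space of sequences $j=(j_n)_{n\ge N}$ of holomorphic maps $j_n:Q_n\to\mathbb C^2$ with finite norm
$$\|j\|=\sup_n\lambda^{-n}\sup_{Q_n}|j_n|.$$
Split the Laurent series in $x$ as $j_n=j_n^++j_n^-$, where $j_n^+$ contains the strictly positive powers. Cauchy's formula on the fixed annulus $\frac12<|x_n|<2$ and the Schwarz lemma give
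$$|j_n^+|\le C\lambda^n\|j\|\,|x_n|\quad(|x_n|<2),\qquad |j_n^-|\le C\lambda^n\|j\|\quad(|x_n|>\tfrac12).$$
For $n\ge N-1$ set
$$f_n=\sum_{N\le k\le n}j_k^+-\sum_{k>n}j_k^-.$$
This is holomorphic on $R_n$, and $f_n-f_{n-1}=j_n$ on $Q_n$. On $R_n$ we have $|x_k|\le|x_{n-1}|\le C|q|^n$ for $N\le k<n$. The terms with $k<n$ therefore contribute at most $C|q|^n\|j\|$, and the others at most $C\lambda^n\|j\|$. Thus
$$\sup_{R_n}|f_n|\le C\lambda^n\|j\|.\tag{8}$$

*Step 2: the fixed point.* Let $\mathcal K(j)_n$ be the right side of (7). If $\|j\|\le1$, then $|M^nf_{n-1}|\le Cn\lambda^n$. So for large $N$ the argument of $\beta$ lies in its domain. The bounds on $\beta$ and (8) give, on the unit ball,
$$|\mathcal K(j)_n|\le Cn|q|^n,\qquad|\mathcal K(j)_n-\mathcal K(j')_n|\le Cn^2|q|^n\lambda^n\|j-j'\|.$$
For large $N$, the map $\mathcal K$ is a contraction of the closed unit ball. Its fixed point solves (7). By (8), the argument of $\pi$ in (6) lies in a fixed compact subset of $W$. Hence (6) defines a holomorphic map $\Psi$.

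*Step 3: comparison with $h$.* Shrink $B$ slightly and put $R'_n=\{|x_n|<5/4,\ |x_{n+1}|>4/5\}$. These sets still cover a punctured neighbourhood of $x=0$. Apply Cauchy's estimates in the coordinates $(\log x_n,\log t_n)$, and then change to $(\log x,\log t)$. This gives $|df_n|\le Cn\lambda^n$ on $R_n'$.

Write $\varphi^{-1}(w)=we^{b(w)}$. Then $b$ and its first logarithmic derivatives are $O(|t|)$. For large $n$, define on $R_n'$
$$\eta=f_n+M^{-n}b\big(z_ne^{M^nf_n}\big).$$
On $R'_{n-1}\cap R'_n$ both definitions equal $f_{n-1}$, by (7). By construction $\Psi=h([ze^\eta])$, and $|\eta|+|d\eta|\le Cn^2\lambda^n$ on $R_n'$. This tends to zero as $x\to0$.

Finally, $\pi^*\omega/\omega_0$ is holomorphic and nowhere zero on $W$. By (6), $\Psi^*\omega/\omega_0$ is the pullback of this function multiplied by $\det(I+df_n)$. It is therefore bounded above and below. ∎

### Proof of Theorem A(1), (2) and (4)

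Extend $\psi(z)=ze^{\eta(z)}$ by $\psi(0,t)=(0,t)$. The extension is continuous.

Take $r$ so small that $\|d\eta\|\le1/2$. In logarithmic coordinates, $\psi$ is then the identity plus a contraction on a convex set, so it is injective there. It commutes with $\log x\mapsto\log x+2\pi i$. For small $B$ and $r$, it therefore defines a continuous injection of $\{|x|<r\}\times B$ into $L$. By invariance of domain this is an open embedding.

So the maps $\Psi$ extend to topological charts of $S$ that cover $E$. Off $E$ they are injective and holomorphic. Their transition maps are continuous, and holomorphic off $\{x=0\}$, so they are holomorphic by Riemann's extension theorem. Thus $S$ is a compact complex surface and $E\cong E_q$ is a smooth curve in it.

A neighbourhood of $E$ is homeomorphic, preserving orientations, to a neighbourhood of $E_q$ in $L$. Hence $E^2=d$. A compact complex surface with a divisor of positive square is projective [BHPV, IV.6]. By the last assertion of Proposition 2, $\omega$ has exactly a simple pole on $E$. It has no zeros, so $E\in|-K_S|$. This gives the del Pezzo pair and part (1), with RH the identity of $U$.

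In the charts, $\|s_E\|\asymp|x|\asymp e^{-\rho\circ\psi}$. So (3) and (5) give formula (1). A holomorphic function satisfies the stated growth bound if and only if it is bounded by a constant times a power of $\|s_E\|^{-1}$. This means that it is meromorphic on $S$, and so regular on $S\setminus E$.

Suppose $(S',E')$ is another del Pezzo compactification of $U$ with the same regular functions. These functions generate both function fields, so the identity of $U$ is a birational map $S\dashrightarrow S'$. Birational maps of smooth surfaces contract only rational curves. Hence neither this map nor its inverse contracts any curve, and it is an isomorphism. This proves (2).

An isomorphism of Sakai pairs preserves the growth condition, so (4) follows from (2). ∎

## 5. Parameters and dynamics

### Proof of Theorem A(3)

Both $Y$ and $S$ are simply connected. Lefschetz duality gives exact sequences
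$$0\to H^1(D,\mathbb Z)\to H_2(U,\mathbb Z)\to\Lambda_Y\to0,$$
$$0\to H^1(E,\mathbb Z)\to H_2(U,\mathbb Z)\to\Lambda_S\to0.$$
Both surjections preserve intersection forms. The first kernel is generated by a small torus at a node of $D$. The second consists of the tubes over 1-cycles of $E$.

By the Hodge index theorem, $\Lambda_S$ is negative definite and $\Lambda_Y$ is negative semidefinite with radical $\mathbb ZD$. Here $D$ is primitive because $Y$ contains a $(-1)$-curve. So the radical $\mathrm{Rad}$ of $H_2(U,\mathbb Z)$ equals both $H^1(E,\mathbb Z)$ and the preimage of $\mathbb ZD$. This gives
$$\Lambda_Y/\mathbb ZD=H_2(U,\mathbb Z)/\mathrm{Rad}=\Lambda_S.$$

Normalise $\omega$ to have period $\pm2\pi i$ on the small torus. For a suitable choice of sign, the standard description of the period map ([Sa], [Fr, §3]) is
$$\chi(\alpha)=\exp\int_{\tilde\alpha}\omega,$$
where $\tilde\alpha\in H_2(U,\mathbb Z)$ is any lift of $\alpha$. The periods of $\omega$ on $\mathrm{Rad}$ are therefore
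$$2\pi i\,\mathbb Z+(\log q)\,\mathbb Z.\tag{9}$$
By the residue theorem, (9) is the period lattice of $\varpi=2\pi i\operatorname{Res}_E\omega$. So $\exp\int\varpi$ identifies $\operatorname{Pic}^0E$ with $\mathbb C^*/q^{\mathbb Z}$.

Represent $\alpha\in\Lambda_S$ as a difference of two smooth curves transverse to $E$. Join their intersection points with $E$ in pairs by arcs in $E$. Remove small discs around these points and attach tubes over the arcs. The result is a lift $\tilde\alpha$. Since $\omega$ vanishes on curves, $\int_{\tilde\alpha}\omega$ is the integral of $\varpi$ over the arcs. With the appropriate sign convention for the residue, this is the Abel–Jacobi image of $\alpha|_E$. ∎

**The surface explicitly.** Let $d\le7$. Then $S$ is a blow-up of $\mathbb P^2$ at $9-d$ points $p_i$ of the cubic $E$, possibly infinitely near. Let $l,e_i$ be the usual basis of $\operatorname{Pic}S$. Theorem A(3) gives
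$$p_i-p_1=\chi(e_i-e_1),\qquad l|_E-3p_1=\chi(l-3e_1)\qquad\text{in }\mathbb C^*/q^{\mathbb Z}.$$

**The dynamics.** Following [Sa], a *$q$-Painlevé equation* is a sequence of isomorphisms $T_n:Y_n\to Y_{n+1}$ of Sakai pairs with the following property. The $Y_n$ are presented as blow-ups of a fixed surface, which identifies their Picard lattices, and all the $T_n$ induce the same isometry $T$ of infinite order.

By Theorem A(4), the $T_n$ identify all the associated del Pezzo pairs with one pair $(S,E)$, and then
$$\mathrm{RH}_{n+1}\circ T_n=\mathrm{RH}_n.$$

When $T$ is a translation, meaning that it acts trivially on $\Lambda_Y/\mathbb ZD$, and $d\le7$, this identification can be made without solving the equation. It is the unique isomorphism preserving $\omega$ and the marking of $\Lambda_S$. Indeed, an automorphism preserving both acts trivially on $\operatorname{Pic}S$, so it descends to $\mathbb P^2$. On $E$ it is a translation fixing $p_1$. It therefore fixes the cubic pointwise and is the identity.

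**The case $|q|=1$.** The computation of (9) uses only $Y$. If $|q|=1$, the group (9) lies on a real line, whereas for a del Pezzo pair the periods on $\mathrm{Rad}$ form a lattice in $\mathbb C$. So no biholomorphism with property A(1) can exist.

## 6. The converse

### Proof of Theorem B

Identify $E$ with $E_q$. After a translation, its normal bundle is $L$.

*A smooth tubular neighbourhood.* Cover $E$ by finitely many holomorphic charts $\kappa_i$ with values in $L$, each inducing the identity on $E$ and on its normal bundle. In the coordinates $(x,t)$, the transition maps have the form $z\mapsto ze^{xc_{ij}(z)}$ with $c_{ij}$ holomorphic.

Since $\gamma$ is affine in logarithmic coordinates, we can average the $\kappa_i$ in those coordinates with a partition of unity. The resulting map $\kappa$ has the form $z\mapsto ze^{xc(z)}$ in each chart, with $c$ smooth. It is the identity on $E$ and a local diffeomorphism along $E$, so it is a diffeomorphism between neighbourhoods of $E\subset S$ and $E_q\subset L$.

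Transport by $\kappa$ the complex structure of $S$ and its 2-form with a pole on $E$, and call them $J$ and $\omega$. Let $J_0$ be the standard complex structure. The residue of $\omega$ is a constant multiple of $dt/t$, and we scale $\omega$ to have the same residue as $\omega_0$. Then the components of $J-J_0$ and $\omega-\omega_0$ in logarithmic coordinates, together with all their logarithmic derivatives, are $O(|x|)$ for $|q|\le|t|\le1$.

*Flatness along $D_0$.* A point of $W\cap\mathbb T$ near $\Gamma$ can be written as $z_n$, where $z=(x,t)$ and $|q|<|t|\le1$. By (2),
$$|x|\le3|q|^{dn(n-1)/2},\qquad |t_n|\ge|q|^{n+1}.$$
Transport by $\gamma^n$ multiplies the bound on each derivative by a polynomial in $n$. Passing to the coordinates $(u_j,v_j)$ multiplies it, locally uniformly, by a fixed power of $|t_n|^{-1}$, since $u_jv_j=t_n$. The factor $|q|^{dn(n-1)/2}$ dominates both.

Hence $J-J_0$ and $\omega-\omega_0$ extend smoothly over $D_0$ and vanish there to infinite order. The extended $J$ is integrable by continuity. By the Newlander–Nirenberg theorem it is a complex structure near $D_0$. Gluing gives a compact complex surface
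$$Y=(S\setminus E)\sqcup D,\qquad D=D_0.$$

*Identification of $Y$.* The curve $D$ is still a cycle of $d$ rational curves. Since $\bar\partial_Jt$ vanishes to infinite order on $D$, the leading term of $t$ along $D$ is a holomorphic local trivialisation of $\mathcal O(-D)|_D$, including at the nodes. It is multiplied by $q$ around the cycle. So $D\cdot D_i=0$ and the parameter is $q$.

If $f$ is a local holomorphic equation of $D$, then $|f|\asymp|t|$. So $f\omega$ is bounded above and below, and $K_Y=-D$.

Since $b_1(S)=0$ and $[E]\neq0$, we have $b_1(S\setminus E)=0$. Hence $b_1(Y)=0$. All plurigenera of $Y$ vanish, so $Y$ is projective and rational by the classification of surfaces [BHPV]. Thus $(Y,D)$ is a Sakai pair.

Formula (1) holds for this pair by (3). By the uniqueness in Theorem A(2), its del Pezzo pair is $(S,E)$. ∎

### Proof of Corollary E

For (1), apply Theorem A, and then Theorem B with $q'$.

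For (2), write $S\setminus E\cong Y\setminus D$ by Theorem B. By [GHK, Proposition 1.3], after blowing up nodes of $D$, the surface $Y$ is obtained from a toric surface by blowing up smooth points of the boundary. The open torus is Zariski open in $Y\setminus D$, and $\omega$ restricts to an invariant form on it. ∎

## 7. First integrals and Birkhoff monodromy

Fix a $q$-Painlevé equation, and write $U_n$ for its spaces of initial conditions. Let $H$ be the pullback to $Y_n$ of an ample class on the fixed surface. The *degree* of a curve is its intersection number with $H$.

A *first integral* is a sequence of holomorphic functions $F_n$ on $U_n\setminus Z_n$ with $F_{n+1}\circ T_n=F_n$. Here the $Z_n\subset Y_n$ are curves of bounded degree, possibly empty, with no component in $D$. It is *moderate* if
$$\log^+|F_0|=O\big(1+\log^2\|s_{D+Z_0}\|\big).$$

**Proposition 3.** *The moderate first integrals are exactly the sequences $F\circ\mathrm{RH}_n$ with $F\in\mathbb C[\mathcal M]$.*

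*Proof.* These sequences are moderate first integrals by Theorem A. Conversely, let $(F_n)$ be one.

*Extension to $U_0$.* The isometry $T$ fixes $D$, and some power $T^k$ acts trivially on the definite lattice $D^\perp/\mathbb ZD$. This power is an Eichler transvection, so for some $v\in D^\perp$,
$$T^{kn}\alpha=\alpha+n(\alpha\cdot D)v-\Big(n\,\alpha\cdot v+\tfrac12n^2v^2\,\alpha\cdot D\Big)D.$$
We have $v^2<0$ because $T$ has infinite order, and $H\cdot D>0$ by the Hodge index theorem. So the iterates of any curve $\Sigma$ with $\Sigma\cdot D>0$ have unbounded degree.

The pullbacks of the $F_n$ to $U_0$ agree. They define a holomorphic function off the intersection of the pullbacks of the $Z_n$. By the previous paragraph, the closure of every curve in this intersection is disjoint from $D$. So the intersection consists of finitely many points and compact curves, and its image in $\mathcal M$ is finite. Since $\mathcal M$ is normal, $F_0$ extends holomorphically to $U_0$.

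*Extension to $S$.* Choose $c\in(\frac12,1)$ such that the circle $\pi(\{|x|=c,\ t=0\})$ misses $Z_0$. For large $n$, formulas (6) and (8) show that $\Psi$ maps $\{|x_n|=c\}$ to points where $\|s_{D+Z_0}\|\asymp|q|^n$. By (2), on these sets
$$\log^+|F_0\circ\Psi|\le Cn^2\le-C'\log|x|.$$
For each $t$ they form a sequence of circles shrinking to $x=0$. Cauchy's estimates show that the Laurent series of $F_0\circ\Psi$ has no terms $x^m$ with $m<-C'$. So $F_0$ is meromorphic along $E$. ∎

**Lax pairs.** Let $\mathcal R_n$ be the ring of rational functions on $Y_n$ that are regular on $U_n\setminus Z_n$, where the $Z_n$ have bounded degree. A *Fuchsian Lax pair* provides, for each $n$, a linear system
$$v(q\zeta)=A(\zeta)v(\zeta).$$
Here $A$ is a square matrix polynomial of degree $m$ over $\mathcal R_n$, and $\det A(\zeta)$ is independent of the point of $U_n$. The system has formal solutions
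$$\Theta_0\Phi(\zeta)=\Phi(q\zeta)A(\zeta),\qquad \zeta^m\,\Xi(q\zeta)\Theta_\infty=A(\zeta)\Xi(\zeta),$$
with $\Phi$ invertible over $\mathcal R_n[[\zeta]]$, $\Xi$ invertible over $\mathcal R_n[[\zeta^{-1}]]$, and $\Theta_0,\Theta_\infty$ constant and invertible.

For example, such solutions exist if the entries of $A$ have bounded degree and each of its two extreme coefficients has constant nonzero eigenvalues that are distinct modulo $q^{\mathbb Z}$. The leading terms are matrices of eigenvectors, and the remaining terms follow by recursion.

Birkhoff's connection matrix [Bi] is $P=\Phi\,\Xi$. It satisfies
$$P(q\zeta)=\zeta^{-m}\Theta_0P(\zeta)\Theta_\infty^{-1}.\tag{10}$$
A *monodromy invariant* is a sequence $(F_n)$ with $F_{n+1}\circ T_n=F_n$, where each $F_n$ is a polynomial in the entries of $P(\zeta)^{\pm1}$ at finitely many points $\zeta$. The Lax pair is *faithful* if its monodromy invariants separate the points of a dense open subset of $U_0$.

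**Lemma 4.** *Let $G(\zeta)$ be a square matrix polynomial over $\mathcal R_n$ such that $G(0)$ has constant characteristic polynomial. Let $v$ be a vector over $\mathcal R_n[[\zeta]]$ with $v(\zeta)=G(\zeta)v(q\zeta)$. Then $v$ is holomorphic on $\mathbb C\times(U_n\setminus Z_n)$, and for each fixed $\zeta$,*
$$\log^+|v(\zeta)|=O(\log^2\mathsf N),\qquad \mathsf N=2+\|s_{D+Z_n}\|^{-1}.$$

*Proof.* Every element of $\mathcal R_n$ is bounded by a power of $\mathsf N$. The coefficients satisfy
$$(I-q^kG_0)v_k=\sum_{i\ge1}q^{k-i}G_iv_{k-i}.$$
The number $\det(I-q^kG_0)$ is independent of the point and tends to $1$. Cramer's rule and induction give $|v_k|\le\mathsf N^{C(k+1)}$, where $C$ is enlarged to cover finitely many initial terms. So the series converges for $|\zeta|\le\frac12\mathsf N^{-C}$ and is bounded there by $2\mathsf N^C$.

Any fixed $\zeta$ is reached from this disc by $O(\log\mathsf N)$ applications of the equation. Each multiplies the bound by at most a fixed power of $\mathsf N$. The estimates are locally uniform, so $v$ is holomorphic. ∎

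### Proof of Theorem C

The first statement is Proposition 3.

Lemma 4 applies to $\Phi(\zeta)$ and to $\Xi(1/\zeta)$, regarded as vectors. Taking determinants in their equations shows that $\det P$ is a unit of $\mathcal R_n$ times a function of $\zeta$ alone. So the entries of $P(\zeta)^{\pm1}$ satisfy the bound of Lemma 4. Every monodromy invariant is therefore a moderate first integral, and lies in $\mathbb C[\mathcal M]$.

The invariants generate a subfield of $\mathbb C(S)$, which defines a dominant rational map from $S$. If the Lax pair is faithful, the general fibre of this map is a single point, so the subfield is all of $\mathbb C(S)$. Finally, a rational function on $S$ is holomorphic on $U_0$ exactly when it belongs to $\mathbb C[\mathcal M]$. ∎

## 8. The cubic surface of $q$-$P(E_6)$

Consider an equation of type $A_2^{(1)}$ presented as the isomonodromic deformation of a $3\times3$ system with $A(\zeta)=A_0+\zeta A_1$. This is the shape of Park's Lax pair [Pa]. We use the following properties of such a presentation.

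- The entries of $A$ are rational functions of bounded degree on $Y_n$, and a general point of $Y_n$ is determined by the conjugacy class of $(A_0,A_1)$.
- The eigenvalues $a_i$ of $A_0$, the eigenvalues $b_j$ of $A_1$, and the zeros $\zeta_k$ of $\det A$ are nonzero and independent of the point.
- Each step $T_n$ is induced by a gauge transformation rational in $\zeta$.

Assume that the twelve points $-a_i/b_j$ and $\zeta_k$ are distinct in $E_q$. Take $\Theta_0=\operatorname{diag}(a_i)$ and $\Theta_\infty=\operatorname{diag}(b_j)$. Rescale a row of $\Phi$ so that $\delta(\zeta)=\det P(\zeta)$ is independent of the point. By (10),
$$P_{ij}(\zeta)=p_{ij}\,\vartheta(b_j\zeta/a_i),\qquad\vartheta(\zeta)=\sum_{k\in\mathbb Z}q^{k(k-1)/2}\zeta^k .$$
For a permutation $\sigma$ of $\{1,2,3\}$ put
$$y_\sigma=\prod_ip_{i\sigma(i)},\qquad\vartheta_\sigma=\prod_i\vartheta(b_{\sigma(i)}\zeta/a_i).$$

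**Theorem D.** *The equations*
$$\sum_\sigma\operatorname{sgn}(\sigma)\,y_\sigma\vartheta_\sigma=\delta,\qquad\prod_{\sigma\text{ even}}y_\sigma=\prod_{\sigma\text{ odd}}y_\sigma\tag{11}$$
*define a cubic surface in an affine space $\mathbb C^3\subset\mathbb C^6$, with the smooth curve $E_q$ at infinity. This surface is $\mathcal M$, and the monodromy map $y=(y_\sigma)$ extends to the map $U\to\mathcal M$ given by Theorem A. In particular, $y$ is the minimal resolution of (11), and is a biholomorphism when $U$ contains no compact curve.*

*Proof.* The equations hold by the definition of the $y_\sigma$.

*Invariance.* The $a_i$ are distinct modulo $q^{\mathbb Z}$, and so are the $b_j$. A rational gauge transformation therefore multiplies $P$ on both sides by diagonal matrices. Hence $\prod_iP_{i\sigma(i)}(\zeta)/\det P(\zeta)$ is conserved. By Theorem C, $y_\sigma\in\mathbb C[\mathcal M]$.

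*Generic injectivity.* The zeros of $\delta$ are the $\zeta_k$ modulo $q^{\mathbb Z}$, so no $\vartheta(b_j\zeta/a_i)$ divides $\delta$. Thus no row or column of $(p_{ij})$ has two zeros. It follows that every nonzero $p_{ij}$ occurs in a nonzero $y_\sigma$, so the $y_\sigma$ determine the support of $(p_{ij})$.

Take an integer matrix on this support with zero row and column sums. Adding enough permutation matrices on the support makes it nonnegative, and hence a sum of such permutation matrices by the Birkhoff–von Neumann theorem. So every Laurent monomial in the nonzero $p_{ij}$ that is invariant under row and column scaling is a Laurent monomial in the $y_\sigma$. Thus $y$ determines $P$ up to these scalings.

If two systems have $\Phi\,\Xi=\Phi'\Xi'$, then $\Phi'^{-1}\Phi=\Xi'\Xi^{-1}$. The left side has poles only at the points $\zeta_kq^{n}$ with $n\le0$, and the right side only at those with $n>0$. This matrix is therefore holomorphic on $\mathbb P^1$, hence constant, and it conjugates $A$ to $A'$. So $y$ is birational from $S$ onto the closure of its image.

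*The equations.* The $\vartheta_\sigma$ and $\delta$ are sections of one line bundle of degree 3 on $E_q$. Let $\sigma\neq\sigma'$ have the same parity and let $\sigma''$ have the opposite parity. Then $\vartheta_\sigma$ and $\vartheta_{\sigma'}$ have no common zero, while $\vartheta_{\sigma''}$ shares one zero with each. These three sections are therefore a basis.

Consequently any four of the $\vartheta_\sigma$ span. The first equation of (11) thus defines an affine $\mathbb C^3$ on which any two $y_\sigma$ are independent affine functions. By unique factorisation, the second equation is nontrivial on this $\mathbb C^3$. So the closure $\bar S\subset\mathbb P^3$ of the image of $y$ is a rational surface of degree at most 3.

*Identification.* By the classification of such surfaces [Do, §9.2], either $\bar S$ is a cubic with at most rational double points, or its normalisation is a surface of minimal degree. In both cases the normalisation has only rational singularities. So the elliptic curve $E$ is not contracted by the birational map to it. Its image lies at infinity, since otherwise the $y_\sigma$ would have no poles on $S$.

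Hyperplane sections of surfaces of minimal degree have only rational components. Hence $\bar S$ is a normal cubic whose section at infinity is a smooth cubic curve isomorphic to $E$. In particular, its affine part is all of (11), and the $y_\sigma$ have at most simple poles on $E$. Together with $1$, they span the four-dimensional space $H^0(S,-K_S)$. Thus $y$ is the anticanonical map of $S$, as claimed. ∎
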